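\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ram}{Ram}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{Rational points of bounded height on curves of given genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
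We determine, up to logarithmic factors, how the bounds of Bombieri--Pila and Heath-Brown for points on a curve depend on its degree $d$ and its geometric genus $g$. The factor $d^2$, which is optimal in terms of the degree alone, can be replaced by $g+d$, and this is best possible in every range of the genus.
\end{abstract}

\maketitle

Let $C$ be an irreducible algebraic curve of degree $d$. We consider the problem of bounding the number of rational points of $C$ of height at most $B$, uniformly in the coefficients of its equations.

\medskip

The problem has two rather different sides. When $d$ is small compared with $\log B$, the count is governed by the power $B^{2/d}$, which is attained by the curve $y=x^d$. When $d$ is larger this power is bounded, and everything depends on the factor in front of it. In terms of the degree alone, that factor is now known to be $d^2$, up to powers of $\log B$.

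\medskip

The examples that reach $d^2$ come from interpolation, which in general produces curves of genus of order $d^2$. This leaves the question of what happens when the genus is smaller. For instance, can a \emph{rational} curve of degree $d$ pass through a positive proportion of the points of the grid $\{1,\dots,d\}^2$? Plane curves of degree $d$ and geometric genus $g$ depend on $3d+g-1$ parameters, so one may guess that the true factor is $g+d$. We prove that this guess is correct, again up to logarithms.

\subsection{The determinant method}
Bombieri and Pila \cite{BP} showed that an irreducible plane curve of degree $d$ has $O_{d,\varepsilon}(B^{1/d+\varepsilon})$ integral points of size at most $B$, and Pila \cite{Pila} gave a version explicit in $d$. Heath-Brown \cite{HB} obtained $O_{d,\varepsilon}(B^{2/d+\varepsilon})$ for rational points. Walsh \cite{Walsh}, building on the global method of Salberger \cite{Sal}, removed the $\varepsilon$.

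The dependence on $d$ was made polynomial by Castryck, Cluckers, Dittmann and Nguyen \cite[Theorems 2 and 3]{CCDN}. For an irreducible plane curve over $\Q$ and $B\ge1$, they bound the numbers of rational and of integral points respectively by
\begin{equation}\label{eq:CCDN}
O\big(d^4B^{2/d}\big)\qquad\text{and}\qquad O\big(d^3B^{1/d}(\log B+d)\big).
\end{equation}
Binyamini, Cluckers and Novikov \cite{BCN} then proved the bound $O(d^2B^{2/d}(\log B)^\kappa)$, with $\kappa$ absolute, answering a question of Salberger. Binyamini, Cluckers and Kato \cite{BCK} gave a $p$-adic proof valid over global fields. Examples in \cite{CCDN} show that the exponent of $d$ cannot be lowered. None of these bounds improves when the genus is small.

\subsection{About the present paper}
We have two aims.

\medskip

\emph{Upper bounds.} The main result is the following.

\begin{theorem}\label{thm:main}
Let $C\subset\pro_n$ be an irreducible complex curve of degree $d$ and geometric genus $g$, and let $B\ge2$. The number of rational points of $C$ of height at most $B$ is
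\[
\ll_n (g+d)\,B^{2/d}(\log B)^{12}.
\]
The number of points of $C\cap\aff^n$ with integer coordinates in $[-B,B]$ is $\ll_n (g+d)B^{1/d}(\log B)^{12}$.
\end{theorem}

The new range is that of large $d$. There we can count the points with their multiplicities, over any number field, and with an absolute constant. We write $H_K$ for the multiplicative Weil height relative to $K$.

\begin{theorem}\label{thm:mult}
There is an absolute constant $c$ with the following property. Let $C\subset \pro_n$ be as above, let $K\subset\C$ be a number field of degree $r$, let $B\ge1$, and put $\lambda=\log B+r\log(2nd)$. If $d\ge c\lambda$, then
\[
\sum_{p\in C\cap\pro_n(K),\ H_K(p)\le B}\mult_p C\ \le\ c\,(g+d)\,\lambda^{12}.
\]
\end{theorem}

In particular, a rational curve of degree $d\ge2$ contains $O(d\log^{12}d)$ points of the grid $\{1,\dots,d\}^2$.

\medskip

\emph{Lower bounds.} Given $d\ge2$ and $0\le g\le (d-1)^2$, we exhibit in Section~\ref{sec:examples} a curve of degree $d$ and genus at most $g$ through at least $(g+d)/2$ points of the same grid. Thus the largest number of grid points on such a curve is $g+d$ within a factor $O(\log^{12}d)$, for all $g$ and $d$.

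\subsection{Final comments}
We have not tried to minimise the exponent $12$, and we do not know whether the logarithms can be removed.

The genus enters here in the opposite direction to the work of Ellenberg and Venkatesh \cite{EV}, who fix $d$ and show that positive genus forces \emph{fewer} points. Closer in spirit is the theorem of Corvaja and Zannier \cite{CZ}, where small genus improves the bound for the order of a torsion point on a curve in a torus. Recently Dolce and Zucconi \cite{DZ} have used point counting and Wronskians to bound the multiplicities of curves in abelian varieties in terms of degree and genus.

\subsection{A further application}
Ailon and Rudnick \cite{AR} studied the common zeros of $a(t)^m-1$ and $b(t)^m-1$ for complex polynomials $a,b$. Theorem~\ref{thm:mult} gives an estimate for the additive counterpart, in which roots of unity are replaced by integers.

\begin{proposition}
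Let $a,b\in\C[t]$ be non-constant polynomials of coprime degrees, the larger of which is $d$. If $m\ge1$ and $d\ge c\log(4dm)$, then
\[
\deg\gcd\Big(\prod_{|j|\le m}(a-j),\ \prod_{|j|\le m}(b-j)\Big)\le c\,d\log^{12}(4dm).
\]
\end{proposition}
\begin{proof}
Since the degrees are coprime, $t\mapsto(a(t),b(t))$ is the normalisation of a rational plane curve of degree $d$. The left-hand side is the sum of the multiplicities of this curve at the integral points of $[-m,m]^2$.
\end{proof}

\subsection{About the proofs}
The determinant method places the points on a number of auxiliary curves of small degree. We shall use roughly $g+d$ of them. B\'ezout's theorem allows each to meet $C$ in roughly $d$ points, and this is the factor that has to be saved. Along a real branch one could appeal to Rolle's theorem. However, a rational point may be an isolated point of the real locus, and $K$ need not be real, so we work on the complex normalisation.

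The saving comes from the following observation. If an auxiliary curve carries many of the points of a small disc, then on that disc it nearly coincides with the osculating curve of $C$. The osculating curve varies algebraically, in a family whose degree is essentially $g+d$, while distinct auxiliary curves are kept apart by Liouville's inequality. The Riemann--Hurwitz formula then bounds the contributions of all these discs at once.

Several ingredients are standard. We estimate the determinant of \cite{BP} by the Schwarz lemma, as for the interpolation determinants of \cite{Laurent}. Taking auxiliary curves of logarithmic degree is done in \cite{BCN,BCK}. Our covering is of Whitney type, in the manner of \cite{FY}, and the factorisation of a differential operator through Wronskians is classical \cite{Polya}. The argument of Section~\ref{sec:ram} is, as far as we know, new.

\section{Notation and conventions}\label{sec:notation}
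Implied constants are absolute unless a dependence is indicated. For a divisor $\fd$ on a compact Riemann surface, $\cL(\fd)$ is the space of meromorphic functions with poles bounded by $\fd$. We normalise $dd^c$ so that $dd^c\log|t|$ is the unit mass at $0$.

We twice use the fact that a union of at most $M$ proper linear subspaces of $\C^N$ cannot contain $\{0,\dots,M\}^N$. Indeed, a non-zero polynomial of degree at most $M$ does not vanish on this set.

\subsection{Three classical estimates}
The first is Liouville's inequality. Let $z_1,\dots,z_m\in K^2$ satisfy $H_K(1:z_a)\le T$. Let $R$ be an integer polynomial of degree at most $k$ in the coordinates of each $z_a$, whose coefficients have absolute values adding up to at most $\Lambda$. Then
\begin{equation}\label{eq:Liouville}
R(z_1,\dots,z_m)=0\qquad\text{or}\qquad |R(z_1,\dots,z_m)|\ge\Lambda^{-r}T^{-km}.
\end{equation}

The second is Schottky's theorem, in the form given by Ahlfors \cite{Ahlfors}. If $h$ is holomorphic on the unit disc and omits the values $0$ and $1$, then
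\begin{equation}\label{eq:Schottky}
\log|h(t)|\le\frac{1+|t|}{1-|t|}\big(7+\max\{0,\log|h(0)|\}\big).
\end{equation}

The third is a consequence of Bloch's theorem.

\begin{lemma}\label{lem:Bloch}
Let $h$ be holomorphic and without zeros on $|t|<s$. If $h$ takes each value at most $N$ times, then $|h'(0)/h(0)|\ll N/s$.
\end{lemma}
\begin{proof}
By Bloch's theorem, the image of $\log h$ contains a disc of radius $\gg s|h'(0)/h(0)|$. This disc cannot contain $N+1$ points congruent modulo $2\pi i$.
\end{proof}

\subsection{Reduction to a plane curve}
Let $X$ be the normalisation of $C$. After permuting the coordinates, we may assume that $C$ is not contained in the hyperplane at infinity. Let $\fa$ be the pull-back of this hyperplane to $X$, a divisor of degree $d$, and let $x_1,\dots,x_n\in\cL(\fa)$ be the affine coordinates.

\begin{lemma}\label{lem:projection}
There are linear combinations $x,y$ of $x_1,\dots,x_n$, with integer coefficients in $[0,d^2]$, such that $x$ has polar divisor $\fa$ and $(1:x:y)$ maps $C$ birationally onto a plane curve $C'$ of degree $d$.
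\end{lemma}
\begin{proof}
At each of the at most $d$ points of $\fa$, the combinations whose pole has less than the full order form a proper subspace. Choose $x$ outside these subspaces. A general fibre of $x$ has $d$ points, with distinct images in $C$. Avoiding $\binom d2$ proper subspaces, we find $y$ taking distinct values on such a fibre. Then $y$ has degree $d$ over $\C(x)$, and the claim follows.
\end{proof}

We fix such $x,y$. Notice that $g\le(d-1)(d-2)/2$. Notice also that the projection multiplies the height $H_K$ of an affine point by at most $(nd^2)^r$.

\subsection{The parameters}
Let $T_0$ be a sufficiently large absolute constant, and set
\[
T=\max\{T_0,(2nd^2)^rB\},\quad L=\log T,\quad k=\lceil 44L\rceil,\quad D=\frac{(k+1)(k+2)}2,\quad \chi=g+d.
\]
Then $k\asymp L$ and $D\asymp L^2$. We also have $2^r\le T$ and $\chi\le d^2\le T$, so that $kd\le T$. Since $D\le2^k$, we have $(D!)^r\le T^{kD}$. Finitely many times we shall absorb a factor $O(L^{O(1)})$ into a factor $T$, which is allowed by the choice of $T_0$.

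Let $Z$ be the set of points $P\in X$ at which $x$ and $y$ take finite values in $K$, with $H_K(1:x(P):y(P))\le T$. On $Z$ we have $|x|,|y|\le T$. Our task is to prove the following.

\begin{proposition}\label{prop:key}
If $d>k$, then $\#Z\ll\chi L^{12}$.
\end{proposition}

From here until the end of Section~\ref{sec:ram} we assume that $d>k$.

\subsection{Wronskians and osculating polynomials}
Let $m_1=1,m_2,\dots,m_D$ be the monomials of degree at most $k$ in two variables. For a polynomial $F=\sum F_lm_l$ we write $\|F\|=\max|F_l|$. As $d>k$, the functions $f_l=m_l(x,y)$ are linearly independent. With $\partial=d/dx$, consider the matrix
\[
\mathcal W=(\partial^sf_l)_{0\le s<D,\ 1\le l\le D}.
\]
Its leading principal minors $W_1,\dots,W_D$ are Wronskians of independent functions, so none of them vanishes identically. We put $W_0=1$.

Let $\fd$ be the sum of $\fa$ and the divisor of zeros of $dx$. The latter has degree at most $2g-2+2d$, so $\deg\fd\le3\chi$.

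\begin{lemma}\label{lem:degrees}
Every minor of $\mathcal W$ belongs to $\cL(3D^2\fd)$.
\end{lemma}
\begin{proof}
Outside the support of $\fd$, the operator $\partial$ preserves regular functions. At a point $Q$ of the support, it lowers the order by at most $1+\ord_Qdx\le2\ord_Q\fd$. Hence $\partial$ maps $\cL(j\fd)$ to $\cL((j+2)\fd)$, and every entry of $\mathcal W$ lies in $\cL((k+2D)\fd)\subset\cL(3D\fd)$.
\end{proof}

\begin{definition}\label{def:osc}
For $2\le i\le D$, the \emph{$i$-th osculating polynomial} is $G_i=m_i+\sum_{l<i}\gamma_lm_l$, where the $\gamma_l\in\C(X)$ are determined by
\[
\partial^sf_i+\sum_{l<i}\gamma_l\,\partial^sf_l=0\qquad(0\le s\le i-2).
\]
\end{definition}

By Cramer's rule, each $W_{i-1}\gamma_l$ is a minor of $\mathcal W$, up to sign. Therefore any linear combination of the coefficients of $G_i$ has degree at most $9D^2\chi$ as a function on $X$. The coefficients are not all constant, since otherwise the equation with $s=0$ would be a linear relation among the $f_l$.

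\subsection{Outline of the steps leading to the bound}
The proof of Proposition~\ref{prop:key} is divided as follows.
\begin{itemize}
\item Step 1: Cover $Z$, apart from $O(\chi L^6)$ points, by $O(\chi L^7)$ discs on which $x$ is a coordinate. This is done in Section~\ref{sec:cover}.
\item Step 2: On each disc, find a polynomial $F$ vanishing at the points of $Z$, and bound its distance from an osculating polynomial in terms of $F(x,y)$. This is done in Section~\ref{sec:det}.
\item Step 3: Show that a disc contains $O(L^5)$ points, up to an excess which is controlled by a measure of total mass $O(\chi L^7)$. This is done in Section~\ref{sec:ram}.
\end{itemize}

The following table compares the orders of magnitude of the two factors for some classes of irreducible curves.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Curves & $d^2$ & Bound for $g+d$\\
\hline
Rational curves of degree $d$ & $d^2$ & $d$\\
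\hline
Plane curves of bidegree $(a,b)$, with $a\ge b\ge1$ & $a^2$ & $ab$\\
\hline
Complete intersections of $n-1$ hypersurfaces of degree $e$ in $\pro_n$ ($n$ fixed) & $e^{2n-2}$ & $e^n$\\
\hline
\end{tabular}
\end{center}

\section{General strategy for the covering}\label{sec:cover}
Let $\Sigma\subset X$ consist of the support of $\fd$ and the zeros of $x$, $y$, $y-1$, $W_1,\dots,W_D$. By Lemma~\ref{lem:degrees}, $\#\Sigma\ll D^3\chi$. Let $\Sigma^0$ be the set of points of $\Sigma$ where $x$ is finite, and let $e_Q$ be the ramification index of $x$ at $Q$. Then
\[
E:=\sum_{Q\in\Sigma^0}e_Q\le\#\Sigma+3\chi\ll\chi L^6 .
\]

We give $Y=X\setminus\Sigma$ the flat metric $|dx|$. For $P\in Y$, let $\delta(P)$ be the radius of the largest disc about $x(P)$ to which the local inverse of $x$ at $P$ extends with values in $Y$. For $s\le\delta(P)$, the set of points at distance less than $s$ from $P$ is mapped isomorphically by $x$ onto a Euclidean disc. We denote this set by $\Delta(P,s)$.

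The function $\delta$ is $1$-Lipschitz. We have $\delta(P)\le|x(P)|$, because $\Sigma$ contains the zeros of $x$. As $x$ is a finite map ramified only in $\Sigma$, every $P\in Y$ is joined to a point $Q\in\Sigma^0$ by a straight segment of length $\delta(P)$. A given Euclidean segment starting at $x(Q)$ has at most $e_Q$ lifts that start at $Q$ and then stay in $Y$. It follows that
\begin{equation}\label{eq:area}
\operatorname{area}\{P\in Y:\delta(P)<s\}\le\pi s^2E\qquad(s>0).
\end{equation}

\begin{proposition}\label{prop:cover}
There is a set $Z_0\subset Z\cap Y$ with the following properties, where $\rho(P)=\delta(P)/4$.
\begin{enumerate}
\item $\#Z_0\ll\chi L^7$, and $T^{-4}\le\rho(P)\le T/4$ for $P\in Z_0$.
\item The discs $\Delta(P,\rho(P)/100)$, for $P\in Z_0$, contain all but $O(\chi L^6)$ points of $Z$.
\item Every point lies in $O(1)$ of the closed discs $\overline{\Delta}(P,\rho(P))$, for $P\in Z_0$.
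\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:Liouville}, two distinct values of $x$ on $Z$ differ by at least $2^{-r}T^{-2}\ge T^{-3}$. So for each $Q\in\Sigma^0$, at most one such value is at distance less than $T^{-3}/2$ from $x(Q)$. Hence at most $E$ points of $Z\cap Y$ have $\delta<T^{-3}/2$. We discard these points and those of $Z\cap\Sigma$.

Put $\varepsilon=1/2000$. Among the remaining points, choose a maximal subset $Z_0$ for which the small discs $\Delta(P,\varepsilon\delta(P))$ are pairwise disjoint. If $P'$ is any remaining point, its small disc meets that of some $P\in Z_0$. Their distance $s$ then satisfies $s\le\varepsilon(2\delta(P)+s)$, so $s\le3\varepsilon\delta(P)<\rho(P)/100$. This gives (2).

On $Z_0$ we have $T^{-3}/2\le\delta\le T$, an interval covered by $O(L)$ dyadic ranges $[s,2s)$. The small discs of the points in one range are disjoint, have area $\gg s^2$, and lie in $\{\delta<3s\}$. By \eqref{eq:area} there are $O(E)$ of them, and (1) follows.

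Finally, suppose that $Q\in\overline\Delta(P,\rho(P))$. Then $\frac45\delta(Q)\le\delta(P)\le\frac43\delta(Q)$. So the small disc about $P$ has area $\gg\delta(Q)^2$ and lies in $\Delta(Q,\delta(Q)/2)$. This proves (3).
\end{proof}

From now on a \emph{disc} is one of the closed discs $\Delta=\overline\Delta(P_0,\rho)$, where $P_0\in Z_0$ and $\rho=\rho(P_0)$. We use on it the coordinate $t=x-x(P_0)$, which is valid for $|t|<4\rho$. We write $Z_\Delta$ for the set of points of $Z$ with $|t|\le\rho/100$.

\section{The determinant argument}\label{sec:det}
Fix a disc $\Delta$. The function $y$ omits $0$ and $1$ on $|t|<4\rho$, and $|y(P_0)|\le T$. By \eqref{eq:Schottky},
\begin{equation}\label{eq:sizes}
|x|,\ |y|\le T^8\qquad\text{for }|t|\le3\rho .
\end{equation}
Cauchy's estimates now give $|\partial^sf_l|\le s!\,T^{8k}\rho^{-s}\le\exp(O(L^3))$ for $s<D$ and $|t|\le2\rho$. Hence
\begin{equation}\label{eq:minors}
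\text{every minor of $\mathcal W$ has absolute value at most $\exp(O(L^5))$ for $|t|\le2\rho$.}
\end{equation}

Given points $t_1,\dots,t_j\in Z_\Delta$ with $j\le D$, we put
\[
\Theta(\tau)=\det\big(f_l(\tau t_a)\big)_{1\le l,a\le j}\qquad(|\tau|\le3).
\]
By \eqref{eq:sizes} and \eqref{eq:Liouville},
\begin{equation}\label{eq:Theta}
|\Theta(\tau)|\le T^{9kD},\qquad\text{and either}\quad\Theta(1)=0\quad\text{or}\quad|\Theta(1)|\ge T^{-2kD}.
\end{equation}

\begin{lemma}\label{lem:aux}
There are an index $i$ with $2\le i\le D$ and a polynomial $F=m_i+\sum_{l<i}F_lm_l$ such that $f=F(x,y)$ vanishes on $Z_\Delta$. Moreover, there are $i-1$ points of $Z_\Delta$ for which $\Theta(1)\neq0$. Each $\Theta(1)F_l$ is, up to sign, a determinant of values of $i-1$ of the functions $f_1,\dots,f_i$ at these points, and $\|F\|\le T^{11kD}$.
\end{lemma}
\begin{proof}
Take any $D$ points of $Z_\Delta$. Expanding the $f_l$ in Taylor series, we see that $\Theta$ vanishes at $\tau=0$ to order at least $D(D-1)/2$. Since $(D-1)/2=k(k+3)/4>11kL$, the Schwarz lemma gives
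\[
|\Theta(1)|\le3^{-D(D-1)/2}\,T^{9kD}<T^{-2kD}.
\]
Thus $\Theta(1)=0$, and the restrictions of $f_1,\dots,f_D$ to $Z_\Delta$ are linearly dependent. (This is trivially true if $\#Z_\Delta<D$.)

Let $i$ be the least index for which the first $i$ restrictions are dependent. As $P_0\in Z_\Delta$ and $f_1=1$, we have $i\ge2$. The first $i-1$ restrictions are independent, which provides the required points. Cramer's rule and \eqref{eq:Theta} give the rest.
\end{proof}

We fix these data for each disc, and call $i$ the \emph{index} of $\Delta$. The function $f$ is not identically zero, and
\begin{equation}\label{eq:f}
|f|\le\exp(O(L^4))\qquad\text{for }|t|\le3\rho .
\end{equation}
The non-zero determinant in Lemma~\ref{lem:aux} also prevents a Wronskian from being too small.

\begin{lemma}\label{lem:wronskian}
We have $|W_{i-1}|\ge\exp(-O(L^5))$ on $\Delta$.
\end{lemma}
\begin{proof}
Put $j=i-1$. For $1\le s\le j$, let $p_s$ be the logarithmic derivative of $W_s/W_{s-1}$. The Wronskians have neither zeros nor poles on $|t|<4\rho$, and their degrees are at most $9D^2\chi$. So Lemma~\ref{lem:Bloch} gives $|p_s|\ll D^2\chi/\rho$ on $\Delta$, and hence $|p_s|\le T^6$.

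Let $\mathcal D_s$ be the monic differential operator of order $s$ that annihilates $f_1,\dots,f_s$, with $\mathcal D_0=1$. Then $\mathcal D_{s-1}f_s=W_s/W_{s-1}$, and therefore $\mathcal D_s=(\partial-p_s)\mathcal D_{s-1}$. Let $h$ be a linear combination of $f_1,\dots,f_j$. The vector $(\mathcal D_0h,\dots,\mathcal D_{j-1}h)$ solves the linear system
\[
\partial(\mathcal D_{s-1}h)=p_s\,\mathcal D_{s-1}h+\mathcal D_sh\quad(1\le s\le j),\qquad \mathcal D_jh=0 .
\]
The matrix of this system has row sums of absolute values at most $T^6+1$. By Gronwall's inequality, on $|t|\le T^{-7}$ the fundamental matrix normalised at $0$ has entries bounded by $2$. Thus
\[
f_l(t)=\sum_{s=1}^jM_s(t)\,(\mathcal D_{s-1}f_l)(0)\qquad(1\le l\le j,\ |t|\le T^{-7}),
\]
where the functions $M_s$ do not depend on $l$ and satisfy $|M_s|\le2$. The matrix $(\mathcal D_{s-1}f_l(0))$ has determinant $W_j(0)$. For the $j$ points given by Lemma~\ref{lem:aux}, we obtain
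\[
|\Theta(\tau)|\le j!\,2^j\,|W_j(0)|\qquad\text{for }|\tau|\le T^{-8}.
\]

We apply the three circles theorem to $\Theta$, with radii $T^{-8}$, $1$ and $3$. Put $\vartheta=\log3/\log(3T^8)$, so that $\vartheta\gg1/L$. By \eqref{eq:Theta},
\[
-2kDL\le\vartheta\log\big(j!\,2^j|W_j(0)|\big)+9kDL .
\]
Hence $\log|W_j(0)|\ge-O(L^5)$. Finally, $\log|W_j|$ is harmonic on $|t|<2\rho$ and at most $O(L^5)$ there, by \eqref{eq:minors}. Harnack's inequality extends the lower bound to $|t|\le\rho$.
\end{proof}

\begin{corollary}\label{cor:close}
At every point of $\Delta$ we have $\|G_i-F\|\le\exp(O(L^5))\max_{s<D}|\partial^sf|$.
\end{corollary}
\begin{proof}
By Definition~\ref{def:osc}, $\sum_{l<i}(\gamma_l-F_l)\partial^sf_l=-\partial^sf$ for $0\le s\le i-2$. Solve this system by Cramer's rule, and use \eqref{eq:minors} and Lemma~\ref{lem:wronskian}.
\end{proof}

\section{The ramification argument}\label{sec:ram}
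Throughout this section we set $\eta=\exp(-L^5)$.

\subsection{Separating the auxiliary polynomials}
We first replace the osculating polynomials by scalar functions.

\begin{lemma}\label{lem:form}
There is a linear form $\ell$ on the polynomials of degree at most $k$, with integer coefficients in $[0,T^5]$, such that:
\begin{enumerate}
\item the functions $\varphi_i=\ell(G_i)$, for $2\le i\le D$, are non-constant and have degree at most $9D^2\chi$;
\item if $F\neq F'$ are the polynomials attached to two discs, then $|\ell(F)-\ell(F')|>2\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $T^2$ discs. The forms with $\ell(G_i)$ constant for some $i$, or with $\ell(F)=\ell(F')$ for some pair $F\ne F'$, lie in at most $D+T^4$ proper subspaces. We choose $\ell$ outside these subspaces, and (1) follows.

By Lemma~\ref{lem:aux}, $\ell(F)-\ell(F')=R/(\Theta(1)\Theta'(1))$, where $\Theta,\Theta'$ are the determinants of the two discs. Here $R$ is the value of an integer polynomial of degree at most $k$ in the coordinates of each of at most $2D$ points of $Z$. The absolute values of its coefficients add up to at most $2DT^5(D!)^2$. Since $r\ll L$, the inequalities \eqref{eq:Liouville} and \eqref{eq:Theta} give $|\ell(F)-\ell(F')|\ge\exp(-O(L^4))>2\eta$.
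\end{proof}

From Corollary~\ref{cor:close} we deduce that, on a disc $\Delta$ of index $i$,
\begin{equation}\label{eq:phi}
|\varphi_i-\ell(F)|\le\exp(O(L^5))\max_{s<D}|\partial^sf| .
\end{equation}
Each point of $Z_\Delta$ is a zero of $f$. Dividing by the corresponding Blaschke factors for the disc $|t|\le3\rho$ and using \eqref{eq:f}, we get
\[
|f|\le(3/4)^{\#Z_\Delta}\exp(O(L^4))\qquad\text{for }|t|\le2\rho .
\]
By Cauchy's estimates, a bound of the same form holds on $\Delta$ for the derivatives $\partial^s f$ with $s<D$. So there is an absolute constant $c_1$ such that
\[
\#Z_\Delta\ge c_1L^5\quad\Longrightarrow\quad|\varphi_i-\ell(F)|<\eta\ \text{ on }\Delta .
\]

\begin{definition}
A disc $\Delta$ is \emph{rich} if $\#Z_\Delta\ge c_1L^5$. Its \emph{region} is the connected component containing $\Delta$ of the open set $\{|\varphi_i-\ell(F)|<\eta\}\subset X$, where $i$ is the index of $\Delta$.
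\end{definition}

By Lemma~\ref{lem:form}(2), the regions of two rich discs of the same index are either disjoint or equal. If they are equal, the two discs have the same polynomial $F$. We regard regions of different indices as distinct.

\subsection{A measure on each region}
Write $\|z\|=(1+|x|^2+|y|^2)^{1/2}$. If $z_0$ is a local equation for $\fa$, then $\tilde z=(z_0,z_0x,z_0y)$ is holomorphic and nowhere zero, and its Euclidean norm is $\|\tilde z\|=|z_0|\,\|z\|$. The measures $dd^c\log\|\tilde z\|$ glue to a positive measure $\mu$ on $X$. It is the pull-back of the Fubini--Study form, so it has total mass $d$.

Let $U$ be a region of index $i$, with polynomial $F$, and put $f=F(x,y)$ as before. On $U$ we define
\[
\Psi=\log\max\Big\{|\varphi_i-\ell(F)|,\ \eta^2\frac{|f|}{\|z\|^k}\Big\},\qquad \nu_U=dd^c\Psi+k\mu .
\]

\begin{proposition}\label{prop:mass}
Each $\nu_U$ is a positive measure on $U$, and the sum over all regions satisfies
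\[
\sum_U\nu_U(U)\ll\chi L^7 .
\]
\end{proposition}
\begin{proof}
Locally we have
\[
\Psi+k\log\|\tilde z\|=\max\big\{\log|\varphi_i-\ell(F)|+k\log\|\tilde z\|,\ \log(\eta^2|z_0^kf|)\big\}.
\]
Since $z_0^kf$ is holomorphic, this function is subharmonic. Hence $\nu_U\ge0$.

The function $\varphi_i$ maps $U$ properly onto a disc of radius $\eta$, with some degree $e_U$. Everywhere on $X$ we have $|f|/\|z\|^k\le D\|F\|\le\exp(O(L^4))$. So the second term in the definition of $\Psi$ is less than $\eta/2$, and $\Psi-\log|\varphi_i-\ell(F)|$ has compact support in $U$. It follows that
\[
\nu_U(U)=e_U+k\mu(U).
\]

Let $\Ram(U)$ be the number of ramification points of $\varphi_i$ in $U$, counted with multiplicity. The connected open surface $U$ has Euler characteristic at most $1$, so the Riemann--Hurwitz formula gives $e_U\le1+\Ram(U)$. The regions of index $i$ are disjoint. Therefore
\[
\sum_{U\text{ of index }i}\big(\Ram(U)+k\mu(U)\big)\le2g-2+2\deg\varphi_i+kd\ll D^2\chi .
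\]
We sum over $i\le D$. The terms equal to $1$ contribute at most the number of discs, which is $O(\chi L^7)$.
\end{proof}

\subsection{Counting in a rich disc}
It remains to compare the zeros of $f$ with the measure $\nu_U$.

\begin{proposition}\label{prop:local}
If $\Delta$ is a rich disc with region $U$, then $\#Z_\Delta\ll L^5+\nu_U(\Delta)$.
\end{proposition}
\begin{proof}
In a neighbourhood of $\Delta$, the function
\[
\psi=\Psi+k\log\|z\|=\log\max\big\{\|z\|^k|\varphi_i-\ell(F)|,\ \eta^2|f|\big\}
\]
is subharmonic, with $dd^c\psi=\nu_U$, and it satisfies $\psi\ge\log(\eta^2|f|)$. Let
\[
\cG(t,w)=\log\frac{|\rho^2-\overline wt|}{\rho|t-w|}
\]
be the Green function of $|t|<\rho$. Take a point $t_0$ with $|t_0|\le\rho/100$ and $f(t_0)\ne0$. We apply the Poisson--Jensen formula at $t_0$ to $\psi$ and to $\log(\eta^2|f|)$, and compare the boundary integrals. As $\cG(t_0,w)\ge1$ for $w\in Z_\Delta$, we obtain
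\begin{equation}\label{eq:Jensen}
\#Z_\Delta\le\int_\Delta\cG(t_0,w)\,d\nu_U(w)+\Big(\psi(t_0)-\log\big(\eta^2|f(t_0)|\big)\Big).
\end{equation}

We now choose $t_0$. We have $\cG(t,w)\le\log(2\rho/|t-w|)$, so the mean of $\cG(t,w)$ over $|t|\le\rho/100$ is $O(1)$, uniformly in $w\in\Delta$. Hence the integral in \eqref{eq:Jensen} is $O(\nu_U(\Delta))$ for at least half of the points $t_0$, in the sense of area. The function $f$ has degree at most $kd\le T$. So the points within distance $\rho/T$ of a zero of $f$ fill an area of at most $\pi\rho^2/T$. We can therefore take $t_0$ such that the integral is $O(\nu_U(\Delta))$ and $f$ has no zeros in $|t-t_0|<\rho/T$.

On $|t-t_0|\le\rho/(2T)$, Lemma~\ref{lem:Bloch} gives $|\partial f/f|\ll T^2/\rho$, and hence $|\partial f/f|\le T^7$. Thus $|f|\le 3|f(t_0)|$ on $|t-t_0|\le T^{-7}$. By Cauchy's estimates,
\[
\max_{s<D}|\partial^sf(t_0)|\le\exp(O(L^3))\,|f(t_0)| .
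\]
Together with \eqref{eq:sizes} and \eqref{eq:phi}, this shows that $\|z\|^k|\varphi_i-\ell(F)|\le\exp(O(L^5))|f|$ at $t_0$. The term in parentheses in \eqref{eq:Jensen} is therefore $O(L^5)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
A disc that is not rich satisfies $\#Z_\Delta\ll L^5$. By Proposition~\ref{prop:cover}(3), the rich discs with a given region $U$ satisfy $\sum_\Delta\nu_U(\Delta)\ll\nu_U(U)$. Propositions~\ref{prop:cover}, \ref{prop:mass} and \ref{prop:local} now give
\[
\#Z\ll\chi L^6+\#Z_0\cdot L^5+\sum_U\nu_U(U)\ll\chi L^{12}.\qedhere
\]
\end{proof}

\section{The general case}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
We have $L\asymp\lambda$, so the hypothesis implies $d>k$ if $c$ is large enough. The points of $C$ at infinity have total multiplicity at most $d$. For an affine point $p$, summing over the points $P\in X$ above $p$, we have
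\[
\mult_pC=\sum_{P}\min_j\ord_P(x_j-x_j(P))\le\sum_{P}(1+\ord_Pdx).
\]
If $p$ is defined over $K$ and $H_K(p)\le B$, all these points $P$ belong to $Z$. The sum in the theorem is thus at most $d+\#Z+3\chi$, and Proposition~\ref{prop:key} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $K=\Q$. We may assume that $d\le(2B+1)^{n+1}$, since otherwise there are fewer than $d$ points to count. Then $\lambda\ll_n\log B$. If $d\ge c\lambda$, both assertions follow from Theorem~\ref{thm:mult}. If $C$ lies in the hyperplane at infinity, the second assertion is empty.

Suppose then that $d<c\lambda$, so that $d\ll_n\log B$. Consider the plane curve $C'$ of Lemma~\ref{lem:projection}. At most $d$ points of $C$ lie at infinity, and at most $d^2$ lie above singular points of $C'$. On the other points the projection is injective. It preserves rationality and integrality, and it multiplies heights by at most $nd^2$.

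If $C'$ is not defined over $\Q$, it has at most $d^2$ rational points, by B\'ezout's theorem applied to $C'$ and a conjugate curve. Otherwise we use \eqref{eq:CCDN} with $nd^2B$ in place of $B$. Since $(nd^2)^{2/d}\ll_n1$, we obtain the bounds $O_n(B^{2/d}\log^4B)$ and $O_n(B^{1/d}\log^4B)$, which are stronger than required.
\end{proof}

\section{Curves with many points}\label{sec:examples}
We finally show that the factor $g+d$ has the correct order.

\begin{proposition}
Let $d\ge2$ and $0\le g\le(d-1)^2$. There is an absolutely irreducible plane curve over $\Q$, of degree $d$ and geometric genus at most $g$, which contains at least $(g+d)/2$ points of $\{1,\dots,d\}^2$.
\end{proposition}
\begin{proof}
Put $b=1+\lfloor g/(d-1)\rfloor$, so that $1\le b\le d$. For a positive integer $N$, consider the curve
\[
\prod_{j=1}^d(x-j)=N\prod_{j=1}^b(y-j).
\]
Both products have simple roots, so their critical values are non-zero. We can thus choose $N$ such that the two sides have no finite critical value in common. A loop around a critical value of one side then acts trivially on the fibre of the other. So the monodromy group of the fibre product is the product of two transitive groups, and the curve is irreducible.

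The curve has degree $d$ and bidegree $(d,b)$, so its genus is at most $(d-1)(b-1)\le g$. It contains the $db$ points of $\{1,\dots,d\}\times\{1,\dots,b\}$, and $db\ge\max\{d,g\}$.
\end{proof}

\begin{remark}
The arithmetic of the grid is essential in Theorem~\ref{thm:main}. Let $\mathsf T_m$ denote the $m$-th Chebyshev polynomial. The curve $\mathsf T_{d-1}(x)=\mathsf T_d(y)$ has degree $d$ and is parametrised by $t\mapsto(\mathsf T_d(t),\mathsf T_{d-1}(t))$. It contains the $(d-1)(d-2)/2$ points
\[
\Big(\cos\frac{j\pi}{d-1},\ \cos\frac{l\pi}{d}\Big),\qquad 0<j<d-1,\quad 0<l<d,\quad j\equiv l\pmod 2 .
\]
So a rational curve of degree $d$ can pass through a positive proportion of a real $d\times d$ grid. Theorem~\ref{thm:main} shows that this cannot happen, for large $d$, when the grid consists of rational numbers whose height is polynomial in $d$.
\end{remark}

\begin{thebibliography}{CCDN20}

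\bibitem[Ahl38]{Ahlfors} L. V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem[AR04]{AR} N. Ailon and Z. Rudnick, \emph{Torsion points on curves and common divisors of $a^k-1$ and $b^k-1$}, Acta Arith. \textbf{113} (2004), 31--38.

\bibitem[BCK25]{BCK} G. Binyamini, R. Cluckers and F. Kato, \emph{Sharp bounds for the number of rational points on algebraic curves and dimension growth, over global fields}, Proc. London Math. Soc. (2025).

\bibitem[BCN24]{BCN} G. Binyamini, R. Cluckers and D. Novikov, \emph{Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth}, Int. Math. Res. Not. (2024).

\bibitem[BP89]{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[CCDN20]{CCDN} W. Castryck, R. Cluckers, P. Dittmann and K. H. Nguyen, \emph{The dimension growth conjecture, polynomial in the degree and without logarithmic factors}, Algebra Number Theory \textbf{14} (2020), 2261--2294.

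\bibitem[CZ08]{CZ} P. Corvaja and U. Zannier, \emph{On the maximal order of a torsion point on a curve in $\mathbb G_m^n$}, Rend. Lincei Mat. Appl. \textbf{19} (2008), 73--78.

\bibitem[DZ26]{DZ} P. Dolce and F. Zucconi, \emph{Uniform bounds for singularities of curves in abelian varieties}, arXiv:2612.13526.

\bibitem[EV05]{EV} J. Ellenberg and A. Venkatesh, \emph{On uniform bounds for rational points on nonrational curves}, Int. Math. Res. Not. (2005), 2163--2181.

\bibitem[FY17]{FY} O. Friedland and Y. Yomdin, \emph{Doubling coverings of algebraic hypersurfaces}, Pure Appl. Funct. Anal. \textbf{2} (2017).

\bibitem[HB02]{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.

\bibitem[Lau91]{Laurent} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

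\bibitem[Pil96]{Pila} J. Pila, \emph{Density of integer points on plane algebraic curves}, Int. Math. Res. Not. (1996), 903--912.

\bibitem[P\'ol22]{Polya} G. P\'olya, \emph{On the mean-value theorem corresponding to a given linear homogeneous differential equation}, Trans. Amer. Math. Soc. \textbf{24} (1922), 312--324.

\bibitem[Sal23]{Sal} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. \textbf{126} (2023), 1092--1133.

\bibitem[Wal15]{Walsh} M. N. Walsh, \emph{Bounded rational points on curves}, Int. Math. Res. Not. (2015), 5644--5658.

\end{thebibliography}

\end{document}
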